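\documentclass[10pt,a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate,natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{case}{Case}
\numberwithin{equation}{section}
\newcommand{\E}{\operatorname{E}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bze}{\boldsymbol{\zeta}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bY}{\mathbf{Y}}
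\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title{Efficiency of distribution tests with limited memory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Whether a distribution on $d$ symbols is uniform, and whether two such distributions agree, can be decided from far fewer than $d$ observations if all of them can be stored. This paper considers tests that see each observation once and retain only $m$ bits. The number of observations they need was known for uniformity in part of the parameter range, while for the two sample problem the known bounds were polynomially far apart. We determine both sample complexities up to constant factors, logarithmic terms included, for every distance $\eps\le 1/20$ and every memory size $m\ge C\log(d/\eps)$. The analysis is related to the high dimensional efficiency of projections, which Aston and Kirch introduced for change point tests. We show that the power of an arbitrary test is controlled by a projection statistic whose search direction is computed from the memory of the test, and we bound the length of this direction sharply. Sparse random projections attain the resulting bounds. In particular, for fixed $\eps$ and until the unrestricted rates are reached, uniformity requires order $d\log(m)/m$ observations and the two sample problem requires order $d/\sqrt m$.
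\end{abstract}

{\bf Keywords: Closeness Testing; Data Streams; High Dimensional Efficiency; Projections; Uniformity Testing}

{\bf AMS Subject Classification: 62G10; 68Q17; 68W27}

\section{Introduction}

Goodness-of-fit and two sample tests on large alphabets have been studied intensively, and their sample complexities are now well understood \citep{Pan,Batu,Chan,Can}. The optimal tests use the histogram of the whole sample. When the data arrive as a stream it may be impossible to store this histogram, and the question becomes how many additional observations make up for a given shortage of memory \citep{DGKR,CY,BOS24}.

We consider two problems on the alphabet $\{1,\ldots,d\}$, each with $T$ i.i.d.\ observations. Distances are measured in total variation, $d_{TV}$.
\begin{itemize}
\item Uniformity ($\cU$): We observe $X_t\sim\bq$ and test $H_0:\bq=\mathbf u$ against $H_1:d_{TV}(\bq,\mathbf u)\ge\eps$, where $\mathbf u$ is the uniform distribution.
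\item Closeness ($\cC$): We observe $(\sigma_t,X_t)$, where the label $\sigma_t$ is a fair sign and $X_t\sim\bq^{\sigma_t}$ given $\sigma_t$. We test $H_0:\bq^+=\bq^-$ against $H_1:d_{TV}(\bq^+,\bq^-)\ge\eps$, with both distributions unknown.
\end{itemize}
With unlimited memory, the number of observations needed for error probabilities $1/3$ is of order
\begin{equation}\label{eq_T0}
T^0_{\cU}=\frac{\sqrt d}{\eps^2},\qquad T^0_{\cC}=\max\left(\frac{\sqrt d}{\eps^2},\frac{d^{2/3}}{\eps^{4/3}}\right),
\end{equation}
see \citet{Pan} and \citet{Chan}.

The study of these problems with $m$ bits of memory was begun by \citet{DGKR}. They gave tests with
\[
T=O\left(\frac{d\log d}{m\eps^4}\right)\ \text{ for }\cU,\qquad T=O\left(\frac{d\sqrt{\log d}}{\sqrt m\,\eps^2}\right)\ \text{ for }\cC,
\]
in certain ranges of $m$. \citet{CY} simplified the tests and widened the ranges. For uniformity, \citet{DGKR} proved that the first rate is optimal if $T\le d^{0.9}$ and $m\ge T^2/d^{0.9}$, and that $T=\Omega(d/(m\eps^2))$ in general. This leaves two polynomial gaps. For small $\eps$ it is not clear whether the sample size for uniformity decreases like $1/m$ or like $1/\sqrt m$. For closeness, we know of no lower bound involving $m$ except the one inherited from uniformity, so that the same question arises even for fixed $\eps$. A different regime, in which the number of observations is unlimited and the states of the machine are counted, is treated by \citet{BOS22}.

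This paper closes both gaps and also determines the logarithmic factors. Put
\begin{equation}\label{eq_h}
\lambda=\frac Td,\qquad h(\lambda)=\min(1,\lambda)\,\log(\lambda+1/\lambda),
\end{equation}
where $\log$ has base two. We show that, up to constant factors and an additive $O(\log T)$, the memory needed is
\begin{equation}\label{eq_m}
m_{\cU}=\frac{h(\lambda)}{\lambda^2\eps^4},\qquad m_{\cC}=\frac{h(\max(\lambda,1))}{\lambda^2\eps^4}
\end{equation}
for all $T$ exceeding a constant multiple of \eqref{eq_T0}.

Our analysis is related to the work of \citet{AK} on high dimensional change point tests. They measure a test by the rate at which a detectable signal may shrink with the dimension, and they compare general tests with one dimensional projections of the data. Their comparison offers a heuristic reading of the factor $1/(\lambda^2\eps^4)$ in \eqref{eq_m}, as the number of random projections that a test has to follow. It also has a loose parallel in our lower bounds, in which an arbitrary test is reduced to a projection statistic.

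Several ideas are taken from earlier work. Conditional means given the state of a test appear in the lower bounds of \citet{DGKR} and \citet{ACLST}, and conditional means of the score in those of \citet{BHO}. The accounting of information over dyadic time scales is inspired by the analysis of the coin problem in \citet{BGW}. The alternatives are variants of those of \citet{Pan} and of the heavy and light symbols of \citet{Batu} and \citet{Val}. Our test combines the sign sketches of \citet{AMS}, a reduction of the alphabet as in \citet{DGKR}, and the statistic of \citet{Chan}.

Section~\ref{sec_proj} defines tests with limited memory and gives the upper bounds. Section~\ref{sec_lower} contains the lower bounds and the resulting sample complexities, which Section~\ref{sec_ex} illustrates. After some conclusions in Section~\ref{sec_concl}, all proofs are collected in Section~\ref{sec_proofs}. Throughout, $d\ge40$ and $0<\eps\le1/20$. The letters $c,C$ denote positive absolute constants, and $\asymp$ denotes equality up to such constants.

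\section{Distribution Tests and Projections}\label{sec_proj}

\subsection{Tests with limited memory}

\begin{definition}\label{def_test}
An {\bf $m$-bit test} uses a random seed, independent of the data, and states $M_0,\ldots,M_T\in\{0,1\}^m$. The state $M_0$ is fixed, and $M_t$ is an arbitrary function of $t$, $M_{t-1}$, the $t$-th observation and the seed. The decision $f\in\{0,1\}$ is a function of $M_T$ and the seed, where $f=1$ means rejection. The test is {\bf valid} if its error probability is at most $1/3$ under every distribution in $H_0$ and in $H_1$.
\end{definition}

Neither the seed nor the time index nor the computation within a step is charged, which makes the lower bounds stronger. Remark~\ref{rem_seed} shows that the upper bounds do not depend on the first two concessions.

Every test for $\cC$ gives a test for $\cU$ with the same $m$ and $T$. Indeed, we can take the labels from the seed and replace $X_t$ by a simulated uniform symbol whenever $\sigma_t=-1$. For the rest of this section we therefore regard $\cU$ as the special case $\bq^-=\mathbf u$ of $\cC$.

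\subsection{Projections}

Let $\bY_t$ be $\sigma_t$ times the $X_t$-th unit vector of $\mathbb R^d$, and put
\[
\bD=(\bq^+-\bq^-)/2,\qquad \boldsymbol\mu=(\bq^++\bq^-)/2.
\]
Then $\E\bY_t=\bD$, and the alternative is $\|\bD\|_1\ge\eps$. In the terminology of \citet{AK}, the projection statistic $\sum_t\langle\bp,\bY_t\rangle$ with search direction $\bp$ has efficiency
\[
\mathcal E(\bD,\bp)=\frac{|\langle\bD,\bp\rangle|}{(\sum_ip_i^2\mu_i)^{1/2}},
\]
and it detects the alternative when $\sqrt T\,\mathcal E$ is large. They show in their model that a random direction loses a factor $d^{1/2}$ against the best (oracle) direction, while the quadratic statistic based on all coordinates loses only $d^{1/4}$.

This leads to the following heuristic. Let $\boldsymbol\mu=\mathbf u$ and $|\Delta_i|=\eps/d$, so that the oracle has efficiency $\eps$. If only $B$ coordinates are kept, the oracle efficiency falls to $\eps(B/d)^{1/2}$, and the quadratic statistic has efficiency $\eps B^{1/4}/d^{1/2}$. Detection thus requires $B\asymp1/(\lambda^2\eps^4)$. Each coordinate receives $\lambda$ observations on average, and its count takes about $h(\lambda)$ bits to store. The product is $m_{\cU}$.

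\subsection{Efficiency of tests based on random projections}

The heuristic fails for alternatives that are concentrated on a few symbols, since a sample of coordinates may miss them. Such alternatives have a large Euclidean norm, so that dense projections detect them. Our test therefore has two parts, and it rejects if either part does.

{\bf Dense part.} Draw $40$ independent vectors $\bs$ of independent fair signs. Reject if $|\sum_t\langle\bs,\bY_t\rangle|>30\sqrt T$ for at least one of them.

{\bf Sparse part.} This part is used only if $\lambda\eps^2<7200$. Let $g=1$ for $\cU$ and $g=\lceil1/\lambda\rceil$ for $\cC$. With a large absolute constant $C_0$, put
\[
D=\lceil d/g\rceil,\qquad \nu=T/D,\qquad B=\frac{C_0}{\lambda^2\eps^4},\qquad \alpha=B/D.
\]
Split the alphabet into $D$ groups of at most $g$ symbols. Select each group independently with probability $\alpha$, and draw a further vector $\bs$ of fair signs. For a selected group $j$, let $N_j$ be the number of observations in the group, and let $V_j$ be the sum of their values $\langle\bs,\bY_t\rangle=\pm1$. Reject if
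\begin{equation}\label{eq_Z}
Z=\sum_{j:N_j\ge2}\frac{V_j^2-N_j}{N_j}>10\sqrt Q,\qquad Q=\#\{j:N_j\ge2\},
\end{equation}
where $j$ runs over the selected groups. This part stops without rejecting if more than $50B$ groups are selected, or if the selected groups receive more than $50B\nu$ observations.

\begin{theorem}\label{th_upper}
There are absolute constants $C_0$ and $C$ such that the following holds. For $T\ge CT^0_{\cU}$, the above test is valid for $\cU$ and uses at most $C(m_{\cU}+\log T)$ bits. For $T\ge CT^0_{\cC}$, it is valid for $\cC$ and uses at most $C(m_{\cC}+\log T)$ bits.
\end{theorem}

\begin{rem}\label{rem_seed}
The proof needs only four-wise independence of the signs within a projection and pairwise independence of the choices made for different groups. After rounding $\alpha$ to a power of two, standard constructions generate these from $O(\log d)$ random bits \citep[see][]{AMS}. Simulated labels and symbols are used only once. Storing the projections and the time index therefore costs only $O(\log T)$ further bits.
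\end{rem}

\section{Efficiency of arbitrary tests with limited memory}\label{sec_lower}

\subsection{Reduction to projections}

In this subsection $X_1,\ldots,X_T$ are any independent observations with finite range, and the seed is fixed. Thus $M_t$ is a function of $t$, $M_{t-1}$ and $X_t$, and it takes at most $2^m$ values.

We will write the derivative of the power along a family of alternatives as the covariance of $f$ with a sum of terms $\langle\bA_{t-1},\bxi_t\rangle$. Here the direction $\bA_{t-1}$ depends on the entire past. The next lemma shows that only the part of this direction which the test remembers can contribute.

\begin{lemma}\label{lem_proj}
Let $\bxi_t$ be a centered random vector that is a function of $X_t$, and let $\bA_t$ be a function of $X_1,\ldots,X_t$. Define the search direction $\bp_t=\E(\bA_t\mid M_t)$. If $f$ is a function of $M_T$ with values in $[0,1]$, then
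\[
\left|\E\Big(f\sum_{t=1}^T\langle\bA_{t-1},\bxi_t\rangle\Big)\right|
=\left|\E\Big(f\sum_{t=1}^T\langle\bp_{t-1},\bxi_t\rangle\Big)\right|
\le\Big(\sum_{t=1}^T\E\langle\bp_{t-1},\bxi_t\rangle^2\Big)^{1/2}.
\]
\end{lemma}

It remains to bound the length of a direction that can be held in memory. The following proposition is the main technical result.

\begin{prop}\label{prop_length}
In the setting of Lemma~\ref{lem_proj}, suppose that each $\bxi_t$ has at most one non-zero coordinate, that $|\xi_{t,i}|\le1$, and that $P(\xi_{t,i}\ne0)\le2/d$ for all $i$. Then $\bS_t=\bxi_1+\cdots+\bxi_t$ satisfies
\[
\E\big\|\E(\bS_t\mid M_t)\big\|^2\le1200\,\frac{m\lambda}{h(\lambda)},\qquad 0\le t\le T.
\]
\end{prop}

Storing $m/h(\lambda)$ coordinates of $\bS_T$, each with variance of order $\lambda$, gives this order. The proof uses the single pass twice. It prevents the memory from concentrating on the few largest coordinates of $\bS_T$, and for $\lambda>1$ it forces the memory to be shared among order $\log\lambda$ time scales.

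\subsection{Efficiency of tests for uniformity}

\begin{theorem}\label{th_U}
Every valid $m$-bit test for $\cU$ satisfies $m\ge c\,m_{\cU}$.
\end{theorem}

There is no restriction on $T$ or $m$ in this theorem.

\subsection{Efficiency of tests for closeness}

For $\lambda<1$, a test for uniformity saves memory because most of the coordinates it follows remain empty. In the two sample problem the null distribution is unknown and may put most of its mass on about $T$ symbols. These symbols carry no signal, but they fill the memory. The next theorem shows that no test can avoid this.

\begin{theorem}\label{th_C}
Every valid $m$-bit test for $\cC$ satisfies $m+\log(T+1)\ge c\,m_{\cC}$.
\end{theorem}

\subsection{Sample complexity}

Let $T_{\cU}(m)$ and $T_{\cC}(m)$ be the smallest sample sizes for which a valid $m$-bit test exists.

\begin{cor}\label{cor_main}
Let $m\ge C\log(d/\eps)$ for a sufficiently large absolute constant $C$.
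\begin{enumerate}[a)]
\item If $m\eps^4\le1$, then
\[
T_{\cU}(m)\asymp T^0_{\cU}+\frac{d}{\eps^2}\sqrt{\frac{\log(2/(m\eps^4))}{m}},\qquad
T_{\cC}(m)\asymp T^0_{\cC}+\frac{d}{\eps^2}\sqrt{\frac{\log(2/(m\eps^4))}{m}}.
\]
\item If $m\eps^4\ge1$, then
\[
T_{\cU}(m)\asymp T^0_{\cU}+\frac{d\log(2m\eps^4)}{m\eps^4},\qquad
T_{\cC}(m)\asymp T^0_{\cC}+\frac{d}{\eps^2\sqrt m}.
\]
\end{enumerate}
\end{cor}

\begin{rem}
The upper bound for $\cU$ extends to goodness-of-fit for any known reference distribution. \citet{Gol} gives a randomized map, applied to each observation separately, that sends the reference to the uniform distribution on $6d$ symbols and keeps $\eps$-distant distributions $\eps/3$-distant.
\end{rem}

\section{Examples}\label{sec_ex}

Three cases show how Corollary~\ref{cor_main} compares with the bounds quoted in the introduction. All statements concern orders of magnitude as $d\to\infty$.

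\begin{case}[Small distance]
Let $\eps=d^{-1/4}$ and $m=\sqrt d$. Both problems require $d^{5/4}\sqrt{\log d}$ observations. The earlier lower bounds were of order $d$.
\end{case}

\begin{case}[Two samples]
Let $\eps$ be fixed and $m=\sqrt d$. Closeness requires $d^{3/4}$ observations, where the earlier bounds were $d^{2/3}$ and $d^{3/4}\sqrt{\log d}$. Uniformity requires only $\sqrt d\log d$.
\end{case}

\begin{case}[Small memory]
Let $\eps$ be fixed and $m=\log^2d$. Uniformity requires $d\log\log d/\log^2d$ observations. This lies strictly between the earlier bounds $d/\log^2d$ and $d/\log d$.
\end{case}

\section{Conclusions}\label{sec_concl}

We have determined the trade-off between memory and sample size for one-pass tests of uniformity and closeness. In both problems a test cannot do better, up to constants, than to fix a set of random projections in advance and follow them. Adapting the search direction to the data brings no gain in order. The two problems have the same memory requirement when $T\ge d$, and they separate when $T$ is much smaller than $d$.

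Some questions remain. Our bounds do not determine the sample complexity when $m$ is below a constant multiple of $\log(d/\eps)$. There the answer depends on whether the seed and the time index are charged. We have made no attempt to optimize the constants. Finally, Lemma~\ref{lem_proj} uses that the future observations are independent of the current state, so that tests with several passes over the data need a further argument.

\section{Proofs}\label{sec_proofs}

\begin{proof}[Proof of Theorem~\ref{th_upper}]
We first record some properties of the parameters. We have $Dg\le2d$. If $g=1$, then $D=d$ and $\nu=\lambda$. If $g>1$, which happens only for $\cC$ with $\lambda<1$, then $T/2\le D\le T$ and $1\le\nu\le2$. The assumptions on $T$ therefore give $\alpha\le1$, provided that $C$ is large compared with $C_0$.

\emph{Memory.} The dense part needs $O(\log T)$ bits. The sparse part stores the numbers of positive and of negative values in each selected group. These are at most $100B$ non-negative integers with sum at most $50B\nu$. The bound
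\[
\log\binom{x+y}{x}\le x\log(1+y/x)+y\log(1+x/y)
\]
is increasing in $x$ and $y$, so $O(Bh(\nu)+1)$ bits suffice. Moreover, $Bh(\nu)$ is of order $m_{\cU}$ or $m_{\cC}$, respectively.

\emph{Size.} Under $H_0$ the dense part rejects with probability at most $40/900$, by the Chebyshev inequality. For the sparse part put
\[
\delta_j=\sum_{i\in j}s_i\Delta_i,\qquad \bar\mu_j=\sum_{i\in j}\mu_i,\qquad \beta_j=\delta_j/\bar\mu_j,
\]
where the sums run over the symbols of group $j$ and $0/0=0$. Condition on the projections and on the group of each observation. The summands of $V_j$ are then independent signs with mean $\beta_j$, independently across groups. Hence $V_j^2-N_j$ has mean $N_j(N_j-1)\beta_j^2$ and variance
\[
2N_j(N_j-1)(1-\beta_j^2)^2+4N_j(N_j-1)^2\beta_j^2(1-\beta_j^2).
\]
It follows that, conditionally,
\begin{equation}\label{eq_Zmom}
\E Z=\Gamma:=\sum_j(N_j-1)_+\beta_j^2,\qquad \var Z\le2Q+4\Gamma.
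\end{equation}
Under $H_0$ we have $\Gamma=0$, so that \eqref{eq_Z} holds with probability at most $0.02$. The size is thus below $1/3$.

\emph{Power if $T\|\bD\|^2\ge7200$.} Since $\E\langle\bs,\bD\rangle^4\le3\|\bD\|^4$, the Paley--Zygmund inequality gives $\langle\bs,\bD\rangle^2\ge\|\bD\|^2/2$ with probability at least $1/12$. For such an $\bs$, the projection statistic has mean at least $60\sqrt T$ in absolute value and variance at most $T$. The dense part therefore fails with probability at most $(11/12)^{40}+1/900<1/3$.

\emph{Power if $T\|\bD\|^2<7200$.} In this case $\lambda\eps^2<7200$, because $\|\bD\|^2\ge\eps^2/d$, and so the sparse part is in use. Let $k$ be the number of selected groups. With sums over the selected groups, put
\[
x_j=T\bar\mu_j,\qquad G=\sum_j\frac{T^2\delta_j^2}{1+x_j},\qquad \kappa=\min(1,\nu).
\]
We first show that there is an absolute constant $C_1$ such that, given the projections,
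\begin{equation}\label{eq_suff}
G\ge C_1(1+\kappa\sqrt k)\quad\Longrightarrow\quad P(Z>10\sqrt Q)\ge0.95.
\end{equation}
For a binomial variable $N$ with $T\ge2$ trials and mean $x>0$, the Cauchy--Schwarz inequality gives
\[
\E(N-1)_+\ge\frac{(\E N(N-1))^2}{\E N^2(N-1)}\ge\frac{\E N(N-1)}{x+2}\ge\frac{x^2}{4(1+x)}.
\]
Furthermore, $\var(N-1)_+\le\min(x,x^2)\le2x^2/(1+x)$. Non-decreasing functions of distinct multinomial counts are non-positively correlated \citep{JP}, and $|\beta_j|\le1$. Thus $\E\Gamma\ge G/4$ and $\var\Gamma\le2G$.

We also have
\begin{equation}\label{eq_Q}
\E Q\le\sum_j\min(1,x_j^2)\le4\kappa^2k+8G.
\end{equation}
This is clear if $\kappa=1$. Otherwise we are in problem $\cU$ with $\kappa=\lambda$ and $x_j=\lambda+T\Delta_j$. A term with $x_j\le2\lambda$ is at most $4\lambda^2$. A term with $x_j>2\lambda$ has $T\Delta_j\ge x_j/2$, and so it is at most $8T^2\Delta_j^2/(1+x_j)$.

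Except with probability $128/G+0.01$, we therefore have $\Gamma\ge G/8$ and $Q\le100(4\kappa^2k+8G)$. For large $C_1$ these imply $10\sqrt Q\le\Gamma/2$. By \eqref{eq_Zmom}, the conditional probability of $Z\le\Gamma/2$ is then at most $0.02+16/\Gamma$. This proves \eqref{eq_suff}.

It remains to bound $G$ from below. Let $\Xi=\sum_j|\delta_j|$, again over the selected groups. For any group, the second and fourth moments of $\delta_j$ give
\[
\E|\delta_j|\ge\Big(\frac13\sum_{i\in j}\Delta_i^2\Big)^{1/2}\ge\frac{1}{\sqrt{3g}}\sum_{i\in j}|\Delta_i|.
\]
Hence $\E\Xi\ge\alpha\eps/\sqrt{3g}$, while $\var\Xi\le\alpha\|\bD\|^2\le7200\,\alpha/T$. Consequently,
\[
P\left(\Xi^2<\frac{\alpha^2\eps^2}{12g}\right)\le\frac{24\cdot7200}{B\lambda\eps^2}\le\frac{24\cdot7200^2}{C_0}\le0.02
\]
for large $C_0$. By the Markov inequality, each of the following has probability at most $0.02$: that $k>50B$, that $\sum_jx_j>50B\nu$, and that the selected groups receive more than $50B\nu$ observations. Outside these four events, the Cauchy--Schwarz inequality, $T\alpha=B\nu$ and $\nu/g\ge\lambda/2$ give
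\[
G\ge\frac{T^2\Xi^2}{k+\sum_jx_j}\ge\frac{B\nu^2\eps^2}{600g(1+\nu)}\ge\frac{\kappa B\lambda\eps^2}{2400}=\frac{\sqrt{C_0}}{2400}\,\kappa\sqrt B.
\]
Since $\kappa$ equals $1$ or $\lambda$, we have $\kappa\sqrt B=\kappa\sqrt{C_0}/(\lambda\eps^2)\ge1$ for large $C_0$. Together with $k\le50B$, this shows that the condition in \eqref{eq_suff} holds for large $C_0$. The test fails with probability at most $0.08+0.05<1/3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_proj}]
The vector $f\bxi_t$ is a function of $M_{t-1}$ and $X_t,\ldots,X_T$. These observations are independent of $(\bA_{t-1},M_{t-1})$, so conditioning on $M_{t-1},X_t,\ldots,X_T$ gives the equality. The variables $\langle\bp_{t-1},\bxi_t\rangle$ are martingale differences, and the inequality follows from the Cauchy--Schwarz inequality.
\end{proof}

The next proofs use a standard consequence of the Donsker--Varadhan formula. Let $\bxi$ be a function of $X$ with $\ln\E e^{\langle\ba,\bxi\rangle}\le\Lambda(\ba)$ for every fixed vector $\ba$. Applying the formula to the law of $X$ given $M$ shows, for any function $\ba(M)$, that
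\begin{equation}\label{eq_DV}
\E\langle\ba(M),\bxi\rangle\le I(M;X)+\E\Lambda(\ba(M)).
\end{equation}
Here $I$ is mutual information in nats, which is at most $m\ln2$ if $M$ takes at most $2^m$ values.

\begin{proof}[Proof of Proposition~\ref{prop_length}]
Put $\bW_t=\E(\bS_t\mid M_t)$ and $b=\max(1,\sqrt\lambda)$. Let $\psi$ be truncation to $[-b,b]$, applied to each coordinate, and define
\[
A_t=\E\langle\psi(\bW_t),\bW_t\rangle=\E\langle\psi(\bW_t),\bS_t\rangle\ge\E\|\psi(\bW_t)\|^2.
\]
Steps 1 and 2 show that
\begin{equation}\label{eq_A}
A_t\le100\,m\lambda/h(\lambda),\qquad t\le T,
\end{equation}
and Step 3 removes the truncation.

Let $\chi(x)=e^x-1-x$. As $\bxi_s$ is centered and has at most one non-zero coordinate, $\E e^{\langle\ba,\bxi_s\rangle}=1+\sum_i\E\chi(a_i\xi_{s,i})$. For any set $\mathcal B$ of times, the sum $\bxi_{\mathcal B}=\sum_{s\in\mathcal B}\bxi_s$ therefore satisfies
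\begin{equation}\label{eq_mgf}
\ln\E e^{\langle\ba,\bxi_{\mathcal B}\rangle}\le\frac{2|\mathcal B|}{d}\sum_i\chi(|a_i|).
\end{equation}

\emph{Step 1: $\lambda\le1$.} Here $b=1$. Take $\theta=\ln(1+1/(2\lambda))$. For $0\le x\le1$, comparing power series gives
\[
\chi(\theta x)\le x^2\chi(\theta)\le x^2\theta(e^\theta-1)/2=x^2\theta/(4\lambda).
\]
By \eqref{eq_DV} and \eqref{eq_mgf} with $\ba=\theta\psi(\bW_t)$, we get $\theta A_t\le m\ln2+\theta A_t/2$. Since $(1+1/(2\lambda))^2\ge\lambda+1/\lambda$, it follows that $A_t\le4m\lambda/h(\lambda)$.

\emph{Step 2: $\lambda>1$.} Fix $t$, and consider the martingale
\[
\bv_s=\E\big(\psi(\bW_t)\mid X_1,\ldots,X_s\big).
\]
Extend it constantly to all integers $s\le0$ and $s\ge t$. Its coordinates are bounded by $b$. For $s\ge0$ it is a function of $M_{\min(s,t)}$, by the independence of the observations.

For integers $1\le r\le3T$ and $bd/4\le\ell\le T$, define
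\[
\mathcal B(r,\ell)=(r-2\ell,\,r-\ell]\cap\{1,\ldots,t\},\qquad
I(r,\ell)=I\big(M_{\min(r,t)};X_{\mathcal B(r,\ell)}\mid X_s,\ s\le r-2\ell\big).
\]
The sum $\bxi_{\mathcal B(r,\ell)}$ is determined by the observations up to time $r$. It is centered and independent of those up to time $r-2\ell$. Hence
\[
\E\langle\psi(\bW_t),\bxi_{\mathcal B(r,\ell)}\rangle=\E\langle\bv_r-\bv_{r-2\ell},\bxi_{\mathcal B(r,\ell)}\rangle.
\]
Take $\theta=d/(8\ell)$. The coordinates of $\ba=\theta(\bv_r-\bv_{r-2\ell})$ lie in $[-1,1]$, and $\chi(x)\le x^2$ on $[0,1]$. We apply \eqref{eq_DV} and \eqref{eq_mgf} conditionally on the observations up to time $r-2\ell$, and obtain
\[
\theta\,\E\langle\psi(\bW_t),\bxi_{\mathcal B(r,\ell)}\rangle\le I(r,\ell)+\frac{2\ell\theta^2}{d}\,\E\|\bv_r-\bv_{r-2\ell}\|^2.
\]
Now sum over $r$. Each time $s\le t$ lies in exactly $\ell$ of the blocks, so the left side sums to $\theta\ell A_t=dA_t/8$. By the orthogonality of martingale increments, $\sum_r\E\|\bv_r-\bv_{r-2\ell}\|^2\le2\ell A_t$, so the last term sums to at most $dA_t/16$. We conclude that
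\begin{equation}\label{eq_scale}
\frac{d}{16}A_t\le\sum_{r=1}^{3T}I(r,\ell).
\end{equation}

We use this for $\ell_j=2^j\lceil bd/4\rceil$, $0\le j<J$, where $J=1+\lfloor\log\sqrt\lambda\rfloor$. These values are admissible, because $\ell_j\le\sqrt\lambda\,bd=T$. For fixed $r$ the blocks $\mathcal B(r,\ell_j)$ are disjoint and consecutive, and each $I(r,\ell_j)$ is conditional on all observations before its block. The chain rule thus gives $\sum_jI(r,\ell_j)\le m\ln2$. Summing \eqref{eq_scale} over $j$ yields $A_t\le48\ln2\cdot m\lambda/J$. As $3J\ge1+\log\lambda\ge h(\lambda)$ and $144\ln2<100$, this proves \eqref{eq_A}.

\emph{Step 3: large coordinates.} Let $\varphi(w)=(|w|-2b)_+^2$ and $\Phi_t=\sum_i\E\varphi(W_{t,i})$, so that $\Phi_0=0$. Since $b\ge1$, we have
\[
\varphi(w+x)\le\varphi(w)+\varphi'(w)x+x^21_{\{|w|>b\}},\qquad |x|\le1.
\]
The state $M_t$ is a function of $(M_{t-1},X_t)$, and $\E(\bS_t\mid M_{t-1},X_t)=\bW_{t-1}+\bxi_t$. Hence $\bW_t=\E(\bW_{t-1}+\bxi_t\mid M_t)$. The Jensen inequality and the independence of $\bxi_t$ and $\bW_{t-1}$ now give
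\[
\Phi_t\le\Phi_{t-1}+\frac2d\sum_iP(|W_{t-1,i}|>b)\le\Phi_{t-1}+\frac{2A_{t-1}}{db^2}.
\]
Because $\lambda\le b^2$, it follows that $\Phi_t\le2\max_sA_s$. Finally, $w^2\le4w\psi(w)+4\varphi(w)$, as is seen by distinguishing $|w|\le4b$ from $|w|>4b$. Therefore $\E\|\bW_t\|^2\le12\max_sA_s$, and the assertion follows from \eqref{eq_A}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_U}]
Let $K=\lfloor d/2\rfloor$, and write $2K$ of the symbols as $(i,\eta)$ with $1\le i\le K$ and $\eta=\pm1$. For $\ba\in[-1/2,1/2]^K$, let $\bq_{\ba}$ give mass $(1+\eta a_i)/d$ to $(i,\eta)$, and mass $1/d$ to the remaining symbol if $d$ is odd. Then $d_{TV}(\bq_{\ba},\mathbf u)=\|\ba\|_1/d$. Let $\mathcal P(\ba)=\E_{\ba}f$ be the power, which is a polynomial in $\ba$. With $\bz$ uniform on $[-1,1]^K$, put
\[
F(\gamma)=\E\,\mathcal P(\gamma\bz),\qquad 0\le\gamma\le10\eps\le1/2.
\]
By the Chebyshev inequality, $\|\bz\|_1\ge K/4$ with probability at least $1-4/(3K)\ge14/15$. On this event $\bq_{10\eps\bz}$ belongs to $H_1$. A valid test therefore has
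\begin{equation}\label{eq_gapU}
F(10\eps)-F(0)\ge\frac23\cdot\frac{14}{15}-\frac13>\frac14.
\end{equation}
We bound $F'$ for a fixed seed. The bound then also holds after averaging over the seed.

For given $\ba$, let $\xi_{t,i}=\eta/(1+\eta a_i)$ if $X_t=(i,\eta)$, and let $\xi_{t,i}=0$ if $X_t$ is not in the $i$-th pair. Under $\bq_{\ba}$ the vector $\bxi_t$ is centered, $\E\xi_{t,i}^2\le3/d$, and $\bxi_t/2$ satisfies the assumptions of Proposition~\ref{prop_length}. Changing $a_i$ to $a_i+y$ multiplies the likelihood by $\prod_t(1+y\xi_{t,i})$. With $\bS_t=\bxi_1+\cdots+\bxi_t$, this gives
\[
\partial_i^2\mathcal P(\ba)=2\E_{\ba}\Big(f\sum_tS_{t-1,i}\,\xi_{t,i}\Big).
\]
Integration by parts shows that $\E z_i\phi(z_i)=\E(1-z_i^2)\phi'(z_i)/2$ for smooth $\phi$. Hence
\[
F'(\gamma)=\sum_i\E\,z_i\,\partial_i\mathcal P(\gamma\bz)
=\gamma\,\E\,\E_{\gamma\bz}\Big(f\sum_t\langle\bA_{t-1},\bxi_t\rangle\Big),\qquad A_{t,i}=(1-z_i^2)S_{t,i}.
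\]
For fixed $\bz$ the observations are independent, so that Lemma~\ref{lem_proj} applies. By Proposition~\ref{prop_length}, the search direction satisfies $\E\|\bp_t\|^2\le4800\,m\lambda/h(\lambda)$. As $\bxi_t$ has at most one non-zero coordinate, $\E\langle\bp_{t-1},\bxi_t\rangle^2\le3\E\|\bp_{t-1}\|^2/d$. Thus
\[
|F'(\gamma)|\le120\,\gamma\lambda\sqrt{m/h(\lambda)}.
\]
Integrating and comparing with \eqref{eq_gapU} gives $6000\,\eps^2\lambda\sqrt{m/h(\lambda)}\ge1/4$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_C}]
For $\lambda>1/1200$ we have $m_{\cC}\asymp m_{\cU}$, and the result follows from Theorem~\ref{th_U}. Let $\lambda\le1/1200$, and put
\[
K=\lfloor d/2\rfloor,\qquad \pi=200T/K\le600\lambda\le1/2,\qquad \rho=8\eps\pi\le1/5.
\]

\emph{Step 1: the alternatives.} Write $2K$ of the symbols as $(i,a)$ with $a=\pm1$. Each pair $i$ has a type $\omega_i$, which determines a rate $r_i$ and a bias $z_i$. A heavy pair has $r_i=1$ and $z_i=0$. A light pair of type $\tau\in\{-1,0,1\}$ has $r_i=\rho$ and $z_i=\tau$. Given the types $\omega$, define
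\[
q^\sigma(i,a)=\frac{r_i(1+a\sigma z_i)}{2\sum_lr_l},\qquad\text{so that}\qquad
d_{TV}(\bq^+,\bq^-)=\frac{\sum_ir_i|z_i|}{\sum_ir_i}.
\]
For $0\le s\le1$, let $\Pi_s$ be the law under which the types are i.i.d.\ as follows. A pair is heavy with probability $\pi$. Otherwise it has type $0$ with probability $1-s$ and each of the types $\pm1$ with probability $s/2$.

To avoid the normalization by $\sum_lr_l$, we use a padded stream of $n=2K$ observations, which are i.i.d.\ given $\omega$. Each equals $(\sigma,(i,a))$ with probability $r_i(1+a\sigma z_i)/(4n)$ and is blank with the remaining probability $w\ge1/2$. Given the positions of the blanks, the other observations are i.i.d.\ from problem $\cC$. Run the given test on the first $T$ of them, and accept if there are fewer than $T$. Together with a counter, this is a test on the padded stream with at most $2^m(T+1)$ states. We denote its states by $M_t$ and its decision by $f$, and we put $m'=\ln(2^m(T+1))$.

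Let $F(s)$ be its rejection probability when $\omega\sim\Pi_s$. Under $\Pi_0$ the null hypothesis holds, so $F(0)\le1/3$. Under $\Pi_1$, the number of heavy pairs lies in $[100T,300T]$ with probability at least $0.98$, by the Chebyshev inequality. On this event at least $K/4$ pairs are light. The ratio of light to heavy mass is then at least $\rho/(6\pi)=4\eps/3$, so that $d_{TV}(\bq^+,\bq^-)\ge\eps$. Moreover, at least $T$ observations are not blank with conditional probability at least $0.98$. It follows that
\begin{equation}\label{eq_gapC}
F(1)-F(0)\ge\frac23\cdot0.98^2-\frac13>\frac14.
\end{equation}
From now on the seed is fixed.

\emph{Step 2: a change of measure.} Let $\mathcal P(\omega)=\E_\omega f$, and let $\omega^{i,\tau}$ be $\omega$ with the $i$-th type replaced by $\tau$. Differentiating the product measure $\Pi_s$ gives
\[
F'(s)=(1-\pi)\sum_i\E_{\Pi_s}\Big[\tfrac12\mathcal P(\omega^{i,1})+\tfrac12\mathcal P(\omega^{i,-1})-\mathcal P(\omega^{i,0})\Big].
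\]
The bracket does not depend on $\omega_i$, so we may multiply it by $1_{\{i\text{ heavy}\}}/\pi$. In this way the effect of a light pair can be computed under a law in which that pair is heavy.

Fix $\omega$, and let $i$ range over its heavy pairs. If observation $t$ is not blank, write $\eta_t=a\sigma$ for its sign. Put $\vartheta=(1-\rho)/(nw)\le2/n$ and
\[
\xi_{t,i}=\rho\,\eta_t1_{\{\text{observation $t$ is in pair }i\}},\qquad
\zeta_{t,i}=\vartheta1_{\{\text{observation $t$ is blank}\}}-(1-\rho)1_{\{\text{observation $t$ is in pair }i\}}.
\]
Both are centered under $\omega$. The likelihood ratio of $\omega^{i,\tau}$ to $\omega$ for the first $t$ observations is
\[
L^\tau_{t,i}=\prod_{l\le t}(1+\zeta_{l,i}+\tau\xi_{l,i}).
\]
Define
\[
U_{t,i}=\tfrac12(L^1_{t,i}+L^{-1}_{t,i})-L^0_{t,i},\qquad O_{t,i}=\tfrac12(L^1_{t,i}-L^{-1}_{t,i}).
\]
Then $U_{0,i}=0$ and $U_{t,i}-U_{t-1,i}=U_{t-1,i}\zeta_{t,i}+O_{t-1,i}\xi_{t,i}$. In terms of vectors indexed by the heavy pairs, we obtain
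\begin{equation}\label{eq_Fprime}
F'(s)=\frac{1-\pi}{\pi}\,\E_{\Pi_s}\E_\omega\Big(f\sum_{t=1}^n\big(\langle\mathbf U_{t-1},\bze_t\rangle+\langle\mathbf O_{t-1},\bxi_t\rangle\big)\Big).
\end{equation}

\emph{Step 3: the length of the search direction.} Suppose that $N$ of the first $t$ observations are in pair $i$. Then $L^0_{t,i}\le(1+\vartheta)^n\rho^N\le e^2\rho^N$, and $L^{\pm1}_{t,i}=L^0_{t,i}\prod(1\pm\eta_l)$, where the product is over these $N$ observations. In particular, $O_{t,i}=0$ if $N=0$, and $U_{t,i}=0$ if $N\le1$. In all cases both are bounded by $e^2\rho^N2^{N-1}$ in absolute value. Since $2\rho\le1$, it follows that
\[
|U_{t,i}|\le2e^2\rho^2,\qquad |O_{t,i}|\le e^2\rho.
\]
Condition on which observations are blank and on the pair of each of the others. The signs of the observations in heavy pairs are then independent and fair. So the coordinates of $\mathbf U_t$ are conditionally independent and centered, and the same holds for $\mathbf O_t$.

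If such a vector $\mathbf V$ has coordinates bounded by $b$, the Hoeffding lemma gives $\ln\E e^{\langle\ba,\mathbf V\rangle}\le b^2\|\ba\|^2/2$. Taking $\ba=\E(\mathbf V\mid M_t)/b^2$ in \eqref{eq_DV} then shows that $\E\|\E(\mathbf V\mid M_t)\|^2\le2b^2m'$. Therefore
\begin{equation}\label{eq_UO}
\E\|\E(\mathbf U_t\mid M_t)\|^2\le8e^4\rho^4m',\qquad \E\|\E(\mathbf O_t\mid M_t)\|^2\le2e^4\rho^2m'.
\end{equation}

\emph{Step 4: conclusion.} For fixed vectors $\ba$ and $\bv$, the variables $\langle\ba,\bze_t\rangle$ and $\langle\bv,\bxi_t\rangle$ are uncorrelated, by the symmetry of the signs. Furthermore,
\[
\E\langle\bv,\bxi_t\rangle^2=\frac{\rho^2\|\bv\|^2}{n},\qquad
\E\langle\ba,\bze_t\rangle^2\le\frac{\|\ba\|^2}{n}+w\vartheta^2K\|\ba\|^2\le\frac{2\|\ba\|^2}{n}.
\]
For fixed $\omega$ we apply Lemma~\ref{lem_proj} to the stacked vectors $(\mathbf U_t,\mathbf O_t)$ and $(\bze_t,\bxi_t)$. Together with \eqref{eq_Fprime} and \eqref{eq_UO}, this gives
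\[
|F'(s)|\le\frac1\pi\sqrt{18e^4\rho^4m'}=64e^2\eps^2\pi\sqrt{18m'}\le C\eps^2\lambda\sqrt{m'}.
\]
Averaging over the seed and comparing with \eqref{eq_gapC} yields $m'\ge c/(\lambda^2\eps^4)=c\,m_{\cC}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_main}]
Let $R(\lambda)=h(\lambda)/\lambda^2$ for $\cU$, and $R(\lambda)=h(\max(\lambda,1))/\lambda^2$ for $\cC$. From \eqref{eq_h} we get, in both cases,
\begin{equation}\label{eq_R}
R(a\lambda)\le\frac{1+\log a}{a}\,R(\lambda),\qquad a\ge1.
\end{equation}
Write the second summand of the relevant expression in the corollary as $d\lambda_*$. Substitution shows that $R(\lambda_*)\asymp m\eps^4$. Since $m\ge\log(1/\eps)$, the whole expression is $O(d/\eps^2)$.

For the upper bounds, let $T$ be a large constant multiple of this expression. By \eqref{eq_R}, $R(\lambda)/\eps^4$ is then an arbitrarily small fraction of $m$. So is $\log T=O(\log(d/\eps))$, if the constant in the assumption on $m$ is large. Theorem~\ref{th_upper} therefore provides a valid $m$-bit test.

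For the lower bounds, the summands $T^0_{\cU}$ and $T^0_{\cC}$ are necessary even with unlimited memory, by \eqref{eq_T0}. We may assume that $T\le d/\eps^2$, so that $\log(T+1)=O(m)$. Theorems~\ref{th_U} and~\ref{th_C} then give $R(\lambda)=O(m\eps^4)=O(R(\lambda_*))$. By \eqref{eq_R} this implies $\lambda_*=O(\lambda)$, which completes the proof.
\end{proof}

\end{document}
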